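\documentclass[reqno,11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\p{\partial}\def\d{\,\mathrm{d}}\def\R{\mathbb{R}}\def\eps{\varepsilon}
\def\l{\langle}\def\r{\rangle}\def\M{\mathfrak{M}}\def\A{\mathcal{A}}\def\B{\mathcal{B}}
\def\L{\mathcal{L}}\def\P{\mathcal{P}}\def\D{\mathcal{D}}\def\E{\mathcal{E}}
\def\G{\mathcal{G}}\def\W{\mathcal{W}}\def\e{\mathbf{e}}\def\vs{\varsigma}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}

\begin{document}
\title[Failure of the Hilbert expansion]{Failure of the Hilbert expansion for the Boltzmann equation with diffusive boundary condition in half-space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

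\begin{abstract}
Jiang, Luo and Tang justified Sone's expansion for the compressible Euler limit of the hard sphere Boltzmann equation when a diffusive wall has exactly the velocity and temperature of the Euler flow. We prove that without this matching the expansion is in general false. For every smooth Euler flow and generic smooth compatible wall data, independent of the Knudsen number $\eps$, no Euler--Prandtl Maxwellian approximates the solution to order $\eps^\beta$ with $\beta>1/4$. The expansion predicts $\beta=1/2$. Moreover, for every layer with a subsonic cross-flow, the approximation is destroyed by perturbations of size $\eps^N$, with $N$ arbitrary. The main tool is a sharp resolvent estimate for the Boltzmann equation linearized at a shear flow of arbitrary amplitude.
\end{abstract}

\section{Introduction}

\subsection{The Boltzmann equation near a diffusive wall}
We study a hard sphere gas with Knudsen number $\eps$,
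\begin{equation}\label{BE}
\p_tF+v\cdot\nabla_xF=\tfrac1\eps B(F,F),\qquad x=(\bar x,x_3)\in\R^3_+,\quad v\in\R^3,
\end{equation}
where
\[
B(F_1,F_2)=\iint_{\R^3\times\mathbb S^2}|(v-v_1)\cdot n|\,\big(F_1(v_1')F_2(v')-F_1(v_1)F_2(v)\big)\d n\d v_1,
\]
$v'=v-((v-v_1)\cdot n)n$ and $v_1'=v+v_1-v'$. The wall $x_3=0$ has tangential velocity $u_w(t,\bar x)$ and temperature $T_w(t,\bar x)$, and it reflects diffusively:
\begin{equation}\label{BC}
F|_{v_3>0}=M_w\int_{v_3<0}|v_3|F\d v,\qquad M_w=\frac1{2\pi T_w^2}e^{-|v-u_w|^2/2T_w}.
\end{equation}
A \emph{solution} is a distributional solution of \eqref{BE}, bounded by some Gaussian in $v$, whose trace satisfies \eqref{BC}. We write $M_{[\rho,u,T]}=\rho(2\pi T)^{-3/2}e^{-|v-u|^2/2T}$.

Sone's asymptotic theory \cite{So} describes $F$ by three pieces. The first is a solution $(\rho_E,u_E,T_E)$ of the compressible Euler system, with pressure $p_E=\rho_ET_E$ and $u_{E,3}=0$ on the wall. The second is a Prandtl layer $(u^b,T^b)(t,\bar x,\zeta)$, $\zeta=x_3/\sqrt\eps$, which adjusts the tangential velocity and the temperature to those of the wall. The third is a Knudsen layer of amplitude $\sqrt\eps$. The resulting Hilbert expansion begins with
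\begin{equation}\label{Meps}
F=\M_\eps+O(\sqrt\eps),\qquad \M_\eps=M_{[\,p_E/(T_E+T^b),\ u_E+(u^b,0),\ T_E+T^b\,]}.
\end{equation}
Jiang, Luo and Tang \cite{JLT} proved this for smooth well-prepared data when $(u_w,T_w)$ is the trace of $(u_E,T_E)$, so that $u^b=T^b=0$. A given wall almost never satisfies this condition. We show that the condition cannot be dropped.

\begin{theorem}[Informal]
Fix any smooth Euler flow. For generic smooth wall data, compatible with it to infinite order at $t=0$, the expansion \eqref{Meps} is false on every time interval $[0,\tau']$, whatever the layer $(u^b,T^b)$. If a given layer has a subsonic cross-flow at one point, then \eqref{Meps} does not survive an $O(\eps^N)$ change of the initial state or of the wall temperature.
\end{theorem}

Three comments fix the scope of this statement.
\begin{enumerate}
\item In the first assertion the wall data do not depend on $\eps$. The initial state may be a global equilibrium, and the mismatch may be arbitrarily small in $C^\infty$. Thus the perturbative extension suggested in a footnote of \cite{JLT} cannot cover mismatches of fixed size.
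\item The second assertion concerns layers that do exist, and it includes the isothermal wall at rest. This obstruction is therefore separate from the ill-posedness of the Prandtl equations \cite{GD,LWY}.
\item We exclude errors $O(\eps^\beta)$ with $\beta>1/4$. We do not prove a deviation of order one, and we do not disprove the Euler limit itself.
\end{enumerate}

\subsection{Fluid limits with boundary layers}
Without boundaries, the compressible Euler limit goes back to Nishida \cite{Ni} and Caflisch \cite{Ca}; see also \cite{GJJ}. In the half-space it has been established for smooth data in situations where the viscous layer has vanishing amplitude: specular reflection \cite{GHW}, accommodation coefficient of order $\sqrt\eps$ \cite{JLT2}, and the matched diffusive wall \cite{JLT}. The relevant Knudsen layer problem is solved in \cite{HW}. Strong viscous layers have been derived from the Boltzmann equation at vanishing Mach number, in analytic classes \cite{JK,KN,JWWZ}.

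For the Navier--Stokes equations, Prandtl's expansion holds for analytic data \cite{SC,WWZ}. In the incompressible case, Grenier \cite{Gr} showed that it is unstable in Sobolev spaces, with a deviation of the order of the fourth root of the viscosity. Grenier and Nguyen reached order one with a small forcing \cite{GN1}, and proved sharp semigroup bounds \cite{GN2}. These works are the closest to ours. Spectral instabilities of compressible shear flows are studied in \cite{YZ,WWWZ}. Cross-flow instability is classical in physics \cite{GSW}, and rigorous incompressible results appear in \cite{LWY,LMWZ}. We know of no earlier proof that a boundary layer expansion fails for the Boltzmann equation in the Euler scaling.

\subsection{Notations}
A bar denotes tangential components, a star complex conjugation, and a superscript $0$ the trace on $x_3=0$. Vectors of $\R^2$ are identified with tangential vectors of $\R^3$. The Kronecker symbol is $I_{ij}$. We put
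\[
\delta=\sqrt\eps,\qquad \nu=1+|v|,\qquad \l f,g\r=\int fg\d v .
\]
The norms in $L^2_v$ with weights $1,\nu,1/\nu$ are $|\cdot|_2,|\cdot|_\nu,|\cdot|_{1/\nu}$. On the wall, $|\cdot|_+$ and $|\cdot|_-$ are the norms of $L^2(|v_3|\d v)$ over $v_3<0$ and $v_3>0$ respectively.

Given $M=M_{[\rho,U,T]}$, let $c=v-U$ and
\[
\Gamma(f,g)=M^{-1/2}\big(B(\sqrt Mf,\sqrt Mg)+B(\sqrt Mg,\sqrt Mf)\big),\qquad \L f=-\Gamma(\sqrt M,f).
\]
Let $\P$ be the orthogonal projection onto $\ker\L=\mathrm{span}\{1,c,|c|^2\}\sqrt M$, and $f^\perp=f-\P f$. The following standard facts \cite{CIP,GPS,Guo} hold uniformly for $(\rho,U,T)$ in compact sets:
\begin{equation}\label{std}
\l\L f,f^*\r\ge c_0|f^\perp|_\nu^2,\quad |\L f|_{1/\nu}\le C|f^\perp|_\nu,\quad |\Gamma(f,g)|_{1/\nu}\le C|f|_\nu|g|_\nu,\quad \P\Gamma=0 .
\end{equation}
The Burnett functions are $\A_{ij}=(c_ic_j-\frac13|c|^2I_{ij})\sqrt M$ and $\B_i=\frac12c_i(|c|^2-5T)\sqrt M$. Let $\hat\A=\L^{-1}\A$ and $\hat\B=\L^{-1}\B$. These functions and their derivatives in $(v,\rho,U,T)$ lie in $L^2_v$ with any polynomial weight. By isotropy, $\l\A,\hat\B\r=\l\B,\hat\A\r=0$ and
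\begin{equation}\label{iso}
\l\A_{lm},\hat\A_{ij}\r=\mu T\big(I_{il}I_{jm}+I_{im}I_{jl}-\tfrac23I_{ij}I_{lm}\big),\qquad \l\B_l,\hat\B_i\r=\kappa T^2I_{il},
\end{equation}
where $\mu(T)>0$ is the viscosity and $\kappa(T)>0$ the heat conductivity.

\subsection{Main results}
Fix an Euler solution on $[0,\tau]\times\R^3_+$, bounded together with all its derivatives, with $\rho_E$ and $T_E$ bounded away from zero. A \emph{profile} is a pair $(u^b,T^b)(t,\bar x,\zeta)\in\R^2\times\R$ such that
\begin{equation}\label{prof}
\sum_{|m|\le3}\|(1+\zeta)^2\p^m_{t,\bar x,\zeta}(u^b,T^b)\|_\infty<\infty,
\end{equation}
and such that the fields
\[
U=\bar u_E^0+u^b,\qquad T=T_E^0+T^b,\qquad \rho=p_E^0/T
\]
satisfy $\inf T>0$ and $(U,T)|_{\zeta=0}=(u_w,T_w)$. No equation is imposed on a profile. The estimate under discussion is
\begin{equation}\label{E}
|F-\M_\eps|\le C_0\,\eps^\beta\,\M_\eps^{\,\alpha},\qquad \beta>\tfrac14,\quad\alpha>\tfrac12 .
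\end{equation}
The factor $\M_\eps^\alpha$ plays the role of Caflisch's weight. With the reference temperature of that weight taken below $\inf T_E$, the bounds of \cite{JLT} give \eqref{E} with the zero profile and $\beta=\frac12$.

Freezing $(t,\bar x)=(t_0,\bar x_0)$ and writing $y$ for $\zeta$ gives a shear flow $(\rho,U,T)(y)$ with constant pressure $P=\rho T$. A \emph{growing mode} is a pair $(z,k)\in\mathbb C\times\R^2$ with $\Re z>0$ for which the compressible Rayleigh equation
\begin{equation}\label{Ray}
\Big(\frac{\phi'}{\rho\omega^2}\Big)'=\Big(\frac{|k|^2}{\rho\omega^2}+\frac3{5P}\Big)\phi,\qquad \phi'(0)=0,\qquad \omega=z+ik\cdot U(y),
\end{equation}
has a nonzero solution in $H^1(\R_+)$. If there is one, the profile is called \emph{unstable at} $(t_0,\bar x_0)$.

\begin{theorem}\label{T1}
Let a profile be unstable at $(t_0,\bar x_0)$, with $0\le t_0<\tau$, and put $x_0=(\bar x_0,0)$. Fix $N\ge1$ and the constants in \eqref{E}. There exist $A,\eps_0>0$, $\varphi\in C_c^\infty(\R^3_+\times\R^3)$ and $\vartheta\in C_c^\infty((0,1)\times\R^2)$ with the following property for every $\eps<\eps_0$.

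Let $F$ be a solution on $[t_0,t_0+A\sqrt\eps\,|\log\eps|]$ with wall data $(u_w,T_w)$. Let $G$ be a solution on the same interval such that either
\begin{itemize}
\item[(a)] the wall data are the same and $G(t_0)=F(t_0)\big(1+\eps^N\varphi(\frac{x-x_0}{\sqrt\eps},v)\big)$, or
\item[(b)] $G(t_0)=F(t_0)$ and the wall data are $\big(u_w,\ T_w+\eps^N\vartheta(\frac{t-t_0}{\sqrt\eps},\frac{\bar x-\bar x_0}{\sqrt\eps})\big)$.
\end{itemize}
Then $F$ and $G$ cannot both satisfy \eqref{E} on this interval.
\end{theorem}

Theorems of Caflisch type allow every initial remainder of size $\eps^N$. By (a), no such theorem holds for a layer that is unstable at $t=0$. The next result shows that instability is common.

\begin{theorem}\label{T2}
Suppose that, for some unit vector $\e\in\R^2$, the function $\e\cdot u^b(t_0,\bar x_0,\cdot)$ attains its maximum at a point $\zeta>0$. If this maximum lies strictly between $0$ and the sound speed $(\frac53T_E^0)^{1/2}$, then the profile is unstable at $(t_0,\bar x_0)$.
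\end{theorem}

\begin{corollary}\label{C}
Let $u_w=0$, and suppose that a family of solutions satisfies \eqref{E} on $[0,\tau]$ for all small $\eps$. Suppose that at $(t_0,\bar x_0)$ some unit vector $\e$ satisfies
\[
\e\cdot\bar u_E^0=0,\qquad \e\cdot\nabla_{\bar x}p_E^0\ne0,\qquad \sup_\zeta|\e\cdot u^b|<(\tfrac53T_E^0)^{1/2}.
\]
Then the profile is unstable there, and Theorem \ref{T1} applies.
\end{corollary}

The first two conditions hold wherever the particle paths of the Euler flow on the wall are curved.

We turn to fixed data. Let $F_\eps^{in}$ be any family converging in $L^\infty$ to $M_{[\rho_E,u_E,T_E]}|_{t=0}$. Let $\W$ be the set of smooth maps $w=(w_u,w_T):\R\times\R^2\to\R^2\times\R$, supported in $[0,\tau]\times\{|\bar x|\le1\}$, with $T_E^0+w_T>0$. It is a Baire space in the $C^\infty$ topology. To $w$ we associate the wall data
\[
(u_w,T_w)=(\bar u_E^0+w_u,\ T_E^0+w_T).
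\]
Call $w$ \emph{regular} if there are $\tau'>0$, a profile and constants $\alpha,\beta,C_0$ such that, for all small $\eps$, some solution with these wall data and initial value $F^{in}_\eps$ satisfies \eqref{E} on $[0,\tau']$.

\begin{theorem}\label{T3}
The regular elements form a meagre subset of $\W$.
\end{theorem}

\subsection{Ideas of the proofs}
We construct no approximate solution. In the variables $(t,x)/\delta$ the Knudsen number is $\delta$ and the layer is an almost steady shear flow. If $F$ and $G$ satisfy \eqref{E}, their difference solves a small perturbation of the equation linearized at this flow. This is where $\beta>\frac14$ is needed. As in \cite{GS,Gr}, we then combine a sharp upper bound on growth with a mode whose growth rate is nearly maximal.

The upper bound is Theorem \ref{TR}: uniformly in $\delta$ and in all frequencies, the kinetic problem grows no faster than the Rayleigh modes. Every production term in the energy identity contains the normal velocity, and mass conservation gives this velocity one normal derivative; compare \cite{KN,JWWZ}. At high frequencies we use a blow-up argument. Its limits are free transport, subsonic potential flow and viscous Couette flow. In the last case the no-slip condition comes from the boundary dissipation, as in \cite{MS}. Sound waves survive the blow-up, and we remove their contribution with the weight suggested by conservation of wave action \cite{BG}.

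For the lower bound, suppose that the difference stays bounded. Its Laplace transform at a growing mode must then obey a solvability condition. A change of the wall temperature violates this condition, through the heat flux across a sublayer of thickness $\sqrt\delta$.

\subsection{Organization of the paper}
Section \ref{S2} treats the viscous layer and proves Theorem \ref{T2}. Section \ref{S3} contains the uniform linear estimates. Section \ref{S4} proves Theorems \ref{T1} and \ref{T3}. The appendix deals with the Couette problem.

\section{Analysis of the viscous layer}\label{S2}

\subsection{The Prandtl equation at the wall}

\begin{lemma}\label{LP}
If a family of solutions satisfies \eqref{E} on a fixed time interval for all small $\eps$, then on that interval
\begin{equation}\label{wall}
\p_\zeta(\mu(T)\p_\zeta U)=\rho(\p_t+U\cdot\nabla_{\bar x})U+\nabla_{\bar x}p_E^0\qquad\text{at }\zeta=0 .
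\end{equation}
\end{lemma}

\begin{proof}
Use the variables $(t,\bar x,\zeta)$ and $M=M_{[\rho,U,T]}$. For bounded $\zeta$ we have $F=M+\sqrt Mr$ with $|r|_\nu=o(\delta^{1/2})$. Put $m=\int v_3F\d v$, which vanishes at $\zeta=0$. By mass conservation, $m/\delta$ converges, against $C^1_c$ test functions, to
\[
\rho V:=-\int_0^\zeta\big(\p_t\rho+\nabla_{\bar x}\cdot(\rho U)\big)\d\zeta' .
\]
For $j=1,2$ we have $\int v_3v_jF\d v=U_jm+\l r,\A_{3j}\r$. Testing \eqref{BE} with $\delta\hat\A_{3j}/\sqrt M$ gives
\[
\tfrac1\delta\l r,\A_{3j}\r=\tfrac1{2\delta}\l\Gamma(r,r),\hat\A_{3j}\r-\big\l(\delta\p_t+\delta\bar v\cdot\nabla_{\bar x}+v_3\p_\zeta)F,\hat\A_{3j}/\sqrt M\big\r .
\]
By \eqref{std} and \eqref{iso}, the right side tends to $-\mu\p_\zeta U_j$ in distributions. Conservation of tangential momentum therefore yields
\[
\rho(\p_t+U\cdot\nabla_{\bar x}+V\p_\zeta)U+\nabla_{\bar x}p_E^0=\p_\zeta(\mu\p_\zeta U).
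\]
All terms are continuous up to $\zeta=0$, where $V=0$.
\end{proof}

\subsection{Growing modes: Proof of Theorem \ref{T2}}
We look for long waves, in the spirit of Drazin and Howard \cite{DH}. The Schwarz lemma will replace any nondegeneracy assumption on the maximum.

Let $W(y)=\e\cdot u^b(t_0,\bar x_0,y)$, with maximum $W_m$ at $y_m>0$. Take $k=K\e$ with $K>0$, and $z=-iK(\e\cdot\bar u_E^0+\mathsf c)$. Then $\Re z=K\Im\mathsf c$. With $H=\rho(W-\mathsf c)^2$, equation \eqref{Ray} becomes
\begin{equation}\label{sys}
\phi'=KH\eta,\qquad \eta'=K\big(H^{-1}-\tfrac3{5P}\big)\phi,\qquad \eta(0)=0 .
\end{equation}
Choose $L>y_m$ with $W\le W_m/2$ on $[L,\infty)$. On $\mathbb D=\mathbb C\setminus(-\infty,0]$ define
\[
J(\xi)=\int_0^L\frac{\d y}{\rho\,(\xi+W_m-W)^2}.
\]
Since $W_m-W\le C(y-y_m)^2$, we have $J(s)\ge C^{-1}s^{-3/2}$ as $s\downarrow0$. Hence $-s_nJ'(s_n)/J(s_n)\ge\frac54$ along some sequence $s_n\downarrow0$.

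For $\xi$ in a compact subset of $\mathbb D$ and $x\ge0$, we have $|s\xi+x|\ge C^{-1}(s+x)$. So $J(s_n\xi)/J(s_n)$ is locally bounded, and a subsequence converges to a holomorphic function $j$ with $j(1)=1$ and $|j'(1)|\ge\frac54$. If $j$ took no negative value, then, being an open map, it would send $\mathbb D$ into $\mathbb D$. The Schwarz lemma would then give $|j'(1)|\le1$. Thus $j(\xi_0)<0$ for some $\xi_0$. Since $j\ge0$ on $(0,\infty)$ and $j(\xi^*)=j(\xi)^*$, we may take $\Im\xi_0>0$.

Now let $\mathsf c=W_m+s_n\xi$ with $\xi$ near $\xi_0$, and let $K=K_0/J(s_n)\to0$ for a constant $K_0>0$. On $[0,L]$ we have $K\int|H|\to0$ and $K\int|H|^{-1}\le C$. The solution of \eqref{sys} with $\phi(0)=1$ therefore satisfies
\[
(\phi,\eta)(L)\to(1,K_0j(\xi))\qquad\text{uniformly in }\xi .
\]
On $[L,\infty)$ use the variable $K(y-L)$. The matrix of \eqref{sys} then differs by $O(K)$ in $L^1$ from the constant matrix with $H=\rho(\infty)\mathsf c^2$. The eigenvalues of the latter tend to $\pm\lambda$, where
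\[
\lambda=\big(1-3W_m^2/(5T(\infty))\big)^{1/2}>0 .
\]
The usual Volterra iteration from infinity gives an exponentially decaying solution, holomorphic in $\xi$. Its value at $y=L$ tends to $(1,-m)$, where $m=\lambda/(\rho(\infty)W_m^2)>0$.

The Wronskian of the two solutions thus converges uniformly, up to sign, to $K_0j(\xi)+m$. Choose $K_0=-m/j(\xi_0)$. By Hurwitz's theorem, for large $n$ the Wronskian has a zero near $\xi_0$. There $\Im\mathsf c>0$, and we have a growing mode. \qed

\begin{proof}[Proof of Corollary \ref{C}]
The function $\e\cdot u^b=\e\cdot U$ vanishes at $\zeta=0$ and at infinity. By \eqref{wall} it is not identically zero. Apply Theorem \ref{T2} to $\e$ or to $-\e$.
\end{proof}

\section{Uniform bounds for the linearized problem}\label{S3}

Fix the shear flow of a profile at one point, and let $M=M_{[\rho,U,T](y)}$. Let $\gamma_0$ be the supremum of $\Re z$ over its growing modes, with $\gamma_0=0$ if there are none. Define
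\[
a=v_3\p_y\log\sqrt M=\frac{v_3}{2T}\Big(U'\cdot c+T'\Big(\frac{|c|^2}{2T}-\frac52\Big)\Big).
\]
At $y=0$, let $\D f$ be the multiple of $\sqrt M$ that is the orthogonal projection of $f$ for the norm $|\cdot|_+$. We study
\begin{equation}\label{R}
\begin{gathered}
(z+ik\cdot v+v_3\p_y+\P a\P+\delta^{-1}\L)f=g_1+\delta^{-1/2}g_2,\qquad y>0,\\
f|_{y=0,\,v_3>0}=\D f+h,\qquad\text{where }\ \P g_2=0,\quad \int_{v_3>0}v_3\sqrt M\,h\d v=0 .
\end{gathered}
\end{equation}
Double bars denote the $L^2_y$ norm of the corresponding norm in $v$. Put
\[
\E(f)^2=\|f\|_2^2+\delta^{-1}\|f^\perp\|_\nu^2+|f-\D f|_+^2+\delta|f|_+^2,\qquad \G^2=\|g_1\|_2^2+\|g_2\|_{1/\nu}^2+|h|_-^2 .
\]
All solutions considered have $\E(f)<\infty$.

\begin{theorem}\label{TR}
For every $\gamma>\gamma_0$ there are $C,\delta_0>0$ such that $\E(f)\le C\G$ for all $\delta<\delta_0$, all $k\in\R^2$ and all $z$ with $\Re z=\gamma$.
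\end{theorem}

\subsection{Moment equations and the energy inequality}
Write
\[
\P f=\Big(\frac pP+\frac{u\cdot c}T+\frac\theta T\Big(\frac{|c|^2}{2T}-\frac52\Big)\Big)\sqrt M,\qquad \Pi=\l f,\A\r,\qquad q=\l f,\B\r .
\]
Put $\varrho=(p-\rho\theta)/T$, $\sigma=\frac52\rho\theta-p$, $\nabla=(ik,\p_y)$ and $\Lambda=1+|k|+|\Im z|$. We have $\sqrt M(v_3\p_y+a)f=v_3\p_y(\sqrt Mf)$ and $\P(af)=\P a\P f+O(|f^\perp|_2)$. Testing \eqref{R} with $\ker\L$ therefore gives, pointwise in $y$,
\begin{align}
\omega\varrho+\nabla\cdot(\rho u)&=O(|g_1|_2+|f^\perp|_2),\label{m0}\\
\rho(\omega u+u_3U')+\nabla p+\nabla\cdot\Pi&=\l g_1,c\sqrt M\r+O(|f^\perp|_2),\label{m1}\\
\tfrac32\omega p+\tfrac52P\,\nabla\cdot u+\nabla\cdot q&=\l g_1,\tfrac12|c|^2\sqrt M\r+O(|f^\perp|_2),\label{m2}\\
\omega\sigma+\tfrac52\rho T'u_3+\nabla\cdot q&=O(|g_1|_2+|f^\perp|_2).\label{m3}
\end{align}
The last equation is \eqref{m2} minus $\frac52T$ times \eqref{m0}.

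When $\Pi$, $q$ and the right sides vanish and $u_3(0)=0$, eliminating $u$ from \eqref{m1}--\eqref{m2} gives \eqref{Ray} for $\phi=p$. The energy identity of this inviscid system shows that $\gamma_0\le\frac12\sup|U'|<\infty$.

Testing \eqref{R} with $\delta\hat\A_{ij}$ gives
\begin{equation}\label{con}
\Pi_{ij}=-\delta\Big(\omega\l f^\perp,\hat\A_{ij}\r+\sum_l\nabla_l\l f,c_l\hat\A_{ij}\r\Big)+O\big(\delta|f|_2+\delta|g_1|_2+\sqrt\delta\,|g_2|_{1/\nu}\big).
\end{equation}
The same formula holds for $q_i$, with $\hat\B_i$ in place of $\hat\A_{ij}$. By \eqref{iso}, up to errors $O(|f^\perp|_2)$,
\begin{equation}\label{con2}
\l f,c_l\hat\A_{ij}\r=\mu\big(u_iI_{jl}+u_jI_{il}-\tfrac23u_lI_{ij}\big),\qquad \l f,c_l\hat\B_i\r=\kappa\theta I_{il}.
\end{equation}
We introduce the flux moments
\[
\tilde p=p+\Pi_{33},\qquad \tilde u_j=\mu^{-1}\l f,v_3\hat\A_{3j}\r\quad(j=1,2),\qquad \tilde\theta=\kappa^{-1}\l f,v_3\hat\B_3\r .
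\]
They differ from $p,u_j,\theta$ by $O(|f^\perp|_2)$. From \eqref{m0}, \eqref{m1} and \eqref{con},
\begin{equation}\label{der}
\begin{aligned}
|u_3'|+|\tilde p'|&\le C(\Lambda|f|_2+|g_1|_2),\\
|\tilde u'|&\le C\big(\Lambda|f|_2+\delta^{-1}|f^\perp|_2+|g_1|_2+\delta^{-1/2}|g_2|_{1/\nu}\big).
\end{aligned}
\end{equation}
Since $v_3\sqrt M$ is orthogonal to $\hat\A$ and $\hat\B$, the boundary condition gives
\begin{equation}\label{tr}
u_3(0)=0,\qquad |\tilde u(0)|+|\tilde\theta(0)|\le C(|f-\D f|_++|h|_-).
\end{equation}

\begin{lemma}\label{LE}
Let $\Re z=\gamma>0$, and let $w(y)>0$ have $w$, $1/w$ and $w'$ bounded. For small $\delta$ we have $\E(f)^2\le C(|\mathcal R_w|+\G^2)$, where $C$ is independent of $\delta,k,\Im z$ and
\[
\mathcal R_w=\Re\int_0^\infty\Big(w\rho\,U'\cdot u+w\frac{T'}T\sigma-w'p\Big)u_3^*\d y .
\]
\end{lemma}

\begin{proof}
Multiply \eqref{R} by $wTf^*$, integrate and take the real part. By orthogonality, the boundary term is $\frac12(wT)(0)\,(|f-\D f|_+^2-|h|_-^2)$. Gaussian integration gives
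\[
\l v_3\P f,\P f^*\r=\frac2T\Re(pu_3^*),\qquad \l a\P f,\P f^*\r=\Re\Big(\frac\rho TU'\cdot u+\frac{5\rho T'}{2T^2}\theta\Big)u_3^* .
\]
So the terms $v_3\p_y$ and $\P a\P$ contribute $\mathcal R_w+O(\sqrt\delta\,\E(f)^2)$ in the interior. The sources contribute at most $C\G\E(f)$. With \eqref{std}, this controls the first three terms of $\E(f)^2$.

For the last term, multiply \eqref{R} by $\delta\mathbf 1_{v_3<0}f^*$. This gives $\delta|f|_+^2\le C\sqrt\delta\,(\E(f)^2+\G^2)$.
\end{proof}

\subsection{The resolvent estimate: Proof of Theorem \ref{TR}}
Suppose that the theorem is false. Then there is a sequence of solutions with $\delta\to0$, $\E(f)=1$ and $\G\to0$. We omit its index and pass to subsequences freely. Since $|U'|+|T'|\le C(1+y)^{-2}$, Lemma \ref{LE} with $w=1$ gives an $L$ such that
\begin{equation}\label{low}
\liminf\int_0^L|u_3|^2\d y>0 .
\end{equation}

\medskip\noindent\textbf{Case 1: $\Lambda$ is bounded.}
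We may assume that $(z,k)$ converges. By \eqref{der} and \eqref{tr}, $u_3$ is bounded in $H_0^1$, so its weak limit is nonzero by \eqref{low}. The weak limit of $(p,u)$ solves the inviscid system. This produces a growing mode with $\Re z=\gamma>\gamma_0$, which is impossible.

\medskip\noindent\textbf{Blow-up when $\Lambda\to\infty$.}
Let $(\Im z,k)/\Lambda\to(\tau_0,k_0)\neq0$, and put $\varpi(y)=\tau_0+k_0\cdot U(y)$. Then $\omega/\Lambda\to i\varpi$ uniformly.

Suppose that $\liminf\int_J|u_3|^2>0$ for some compact set $J\subset[0,\infty)$. The measure
\[
\mathsf m=(|f|_2^2+\delta^{-1}|f^\perp|_\nu^2)\d y+\frac{(|g_1|_2^2+|g_2|_{1/\nu}^2)\d y+\Lambda^{-1}|\tilde u(0)|^2\,\mathrm{Dirac}_0}{\G^2+\Lambda^{-1}}
\]
has bounded mass. Hence there is a point $y_1\ge0$, within $1/\Lambda$ of $J$, such that
\[
0<\int\frac{\d\mathsf m(y)}{1+\Lambda^2(y-y_1)^2}\le C\int_{|y-y_1|\le1/\Lambda}|u_3|^2\d y .
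\]
Indeed, when integrated over all such $y_1$, the first integral is at most $C/\Lambda$ and the second is at least $1/(C\Lambda)$.

Put $Y=\Lambda(y-y_1)$, and multiply the solution by a constant so that $\int_{|Y|\le1}|u_3|^2\d Y=1$. Then, in $L^2((1+Y^2)^{-1}\d Y)$, the quantities $|f|_2$ and $\delta^{-1/2}|f^\perp|_\nu$ are bounded, while $|g_1|_2$ and $|g_2|_{1/\nu}$ tend to zero. After a bounded translation of $Y$, we may assume one of the following:
\begin{itemize}
\item $\Lambda y_1\to\infty$, and the limit domain is $\R$;
\item $y_1=0$, the limit domain is $\R_+$, and $\tilde u(0)\to0$.
\end{itemize}
Let $y_1\to y_\infty\in J$. We keep the same letters for the weak limits, whose coefficients are frozen at $y_\infty$. They belong to the same weighted space. By \eqref{der}, $u_3$ converges locally uniformly. So \emph{the limit $u_3$ is not zero, and it vanishes at $Y=0$ if the domain is $\R_+$.}

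\medskip\noindent\textbf{Case 2: $\delta\Lambda^2\to\infty$.}
Blow up with $J=[0,L]$ and divide \eqref{R} by $\Lambda$. The collision term and the sources tend to zero. The limit satisfies
\[
f=\P f,\qquad v_3\p_Yf+i(\tau_0+k_0\cdot v)f=0 .
\]
Thus $f(Y_2)/\sqrt M$ and $f(Y_1)/\sqrt M$ are polynomials in $v$ which differ by the factor
\[
\exp\big(-i(Y_2-Y_1)(\tau_0+k_0\cdot v)/v_3\big).
\]
For $Y_1\ne Y_2$ this factor is not a rational function. Hence $f=0$, a contradiction.

\medskip\noindent\textbf{Case 3: $\Lambda\to\infty$ and $\delta\Lambda^2\to\chi_0\in[0,\infty)$.}
If $k_0\ne0$, choose $\epsilon_1>0$ with $4\epsilon_1^2<\frac53|k_0|^2\inf T$. If $k_0=0$, then $|\varpi|=1$, and we take $\epsilon_1=\frac14$. We claim that
\begin{equation}\label{claim}
u_3\to0\quad\text{in $L^2$ on every compact subset $J$ of }\{|\varpi|\le2\epsilon_1\}.
\end{equation}
Otherwise $k_0\ne0$ and we blow up on $J$. Write $\nabla_0=(ik_0,\p_Y)$ and $\Delta_0=\p_Y^2-|k_0|^2$. Note that $\Lambda\Pi$ is bounded in $L^2_{loc}$. Dividing \eqref{m2} by $\Lambda$ gives in the limit
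\begin{equation}\label{div}
\tfrac32i\varpi p+\tfrac52P\,\nabla_0\cdot u=0 .
\end{equation}

\emph{Suppose first that $|\omega(y_1)|\to\infty$.} Then $\omega/\omega(y_1)\to1$ locally uniformly in $Y$. Divide \eqref{m1} by $\omega(y_1)$. Its tangential part shows that $\Lambda p/\omega(y_1)$ converges in distributions to some $\pi$. In the limit, $\rho u+\nabla_0\pi=0$ and $p=i\varpi\pi$. With \eqref{div} we obtain
\[
u_3''=\Big(|k_0|^2-\frac{3\varpi^2}{5T}\Big)u_3 .
\]
The coefficient is positive. The weighted bound and the boundary condition then force $u_3=0$, a contradiction.

\emph{Suppose next that $\omega(y_1)\to\omega_1$.} Then $\Re\omega_1=\gamma$ and $\varpi(y_\infty)=0$, so that $\nabla_0\cdot u=0$. Moreover $\omega\to\omega_1+ib_1Y$, where $b_1=k_0\cdot U'(y_\infty)$. By \eqref{con} and \eqref{con2},
\[
\Lambda\Pi\to-\chi_0\mu\big(\nabla_0u+(\nabla_0u)^T\big).
\]
As before, $\Lambda p$ converges in distributions to some $\pi$, and \eqref{m1} becomes
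\[
\rho\big((\omega_1+ib_1Y)u+u_3U'\big)+\nabla_0\pi=\chi_0\mu\Delta_0u .
\]
Eliminating $\pi$, we find for $\Omega=\Delta_0u_3$ the equation
\[
\rho(\omega_1+ib_1Y)\Omega=\chi_0\mu\Delta_0\Omega .
\]
If $\chi_0=0$, then $\Omega=0$. If $\chi_0>0$, then \eqref{der} bounds $\p_Y\tilde u$ in the weighted space. Since $u_3'=-ik_0\cdot\bar u$, the function $\Omega$ lies in that space. On $\R_+$ we also have $\bar u(0)=0$. Hence $u_3(0)=u_3'(0)=0$, and so $\int_0^\infty e^{-|k_0|Y}\Omega\d Y=0$. Lemma \ref{LA} now gives $\Omega=0$ on either domain.

Thus $\Delta_0u_3=0$ in all cases, and again $u_3=0$. This contradiction proves \eqref{claim}.

\smallskip
We return to the original sequence. Let $w$ be a smooth positive function of $\varpi$, equal to $1/|\varpi|$ where $|\varpi|\ge\epsilon_1$. Let $\chi$ be a smooth function of $\varpi$, equal to $0$ where $|\varpi|\le\epsilon_1$ and to $1$ where $|\varpi|\ge2\epsilon_1$. Split the integrand of $\mathcal R_w$ with $\chi$ and $1-\chi$. The second part tends to zero, by \eqref{claim} and the decay of $U'$, $T'$ and $w'$.

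For the first part, let $\psi\in W^{1,\infty}(\R_+)$. Test \eqref{m3} and the tangential part of \eqref{m1} with $\psi u_3^*/\Lambda$. Since $u_3(0)=0$, $\|u_3'\|_{L^2}\le C\Lambda$ and $\Pi,q\to0$ in $L^2$, we obtain
\[
\int\psi\,\varpi\sigma\,u_3^*\d y\to0,\qquad \int\psi\,(\rho\varpi\bar u+k_0p)\,u_3^*\d y\to0 .
\]
Take $\psi=\chi wT'/(T\varpi)$ in the first limit and $\psi=\chi wU_j'/\varpi$ in the $j$-th component of the second. As $k_0\cdot U'=\varpi'$, this gives
\[
\mathcal R_w=-\Re\int\chi\Big(w\frac{\varpi'}\varpi+w'\Big)p\,u_3^*\d y+o(1).
\]
The bracket vanishes on the support of $\chi$. So $\mathcal R_w\to0$, which contradicts Lemma \ref{LE}. \qed

\medskip
The threshold $\gamma_0$ is optimal. At a growing mode, take $f=\P f$ equal to the inviscid solution, and remove the wall values of $\bar u$ and $\theta$ with the factor $e^{-y/\sqrt\delta}$. Then $\E(f)$ stays away from zero, while $\G=O(\delta^{1/4})$.

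\subsection{The solvability condition at a growing mode}

\begin{lemma}\label{LS}
Fix a growing mode $(z,k)$. There are a nonzero $\Psi\in L^2(\R_+\times\R^3)$ and a constant $c_1\ne0$ such that every solution of \eqref{R} satisfies
\begin{multline}\label{solv}
\Big|\int_0^\infty\l g_1,\Psi\r\d y+c_1\sqrt\delta\,\tilde\theta(0)\Big|\\
\le C\Big(\sqrt\delta\,\big(|\tilde u(0)|+\|f\|_2\big)+\|f^\perp\|_2+\delta^{1/4}\big(\|g_1\|_2+\|g_2\|_{1/\nu}\big)\Big).
\end{multline}
\end{lemma}

\begin{proof}
Let $\phi$ solve \eqref{Ray}; note that $\phi(0)\ne0$. Define the $H^1$ functions
\[
\psi_0=\frac{2\phi}{5P\omega},\qquad \psi=\frac{(-ik\phi,\ \phi')}{\rho\omega^2},
\]
and put $\Psi=(\frac12\psi_0|c|^2+\psi\cdot c)\sqrt M$. Multiply \eqref{m2} by $\psi_0$ and \eqref{m1} by $\psi$, add, and integrate by parts. The coefficients of $p,\bar u,u_3$ are respectively
\[
\tfrac32\omega\psi_0+ik\cdot\bar\psi-\psi_3',\qquad \tfrac52Pik\psi_0+\rho\omega\bar\psi,\qquad -\tfrac52P\psi_0'+\rho\omega\psi_3+\rho U'\cdot\bar\psi ,
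\]
and all three vanish. Since $u_3(0)=\psi_3(0)=0$, what remains is
\begin{equation}\label{pair}
\int_0^\infty\l g_1,\Psi\r\d y+\psi_0(0)q_3(0)+\sum_{j=1}^2\psi_j(0)\Pi_{3j}(0)=O(\|f^\perp\|_2).
\end{equation}

We now compute the wall fluxes. By \eqref{m3} and \eqref{con},
\begin{align*}
\tfrac52\rho\omega\tilde\theta+q_3'&=\omega\tilde p-\tfrac52\rho T'u_3+O(|f^\perp|_2+|g_1|_2),\\
q_3&=-\delta(\kappa\tilde\theta)'+O\big(\delta|f|_2+\delta|g_1|_2+\sqrt\delta\,|g_2|_{1/\nu}\big).
\end{align*}
Let $\eta=e^{-my/\sqrt\delta}$, where $m^2=5\rho\omega/(2\kappa)$ at $y=0$ and $\Re m>0$. Multiply the first equation by $\eta$, and integrate by parts twice, using the second. This gives
\[
-q_3(0)+\sqrt\delta\,m(\kappa\tilde\theta)(0)+\int_0^\infty\big(\tfrac52\rho\omega-m^2\kappa\big)\tilde\theta\,\eta\d y=\text{errors}.
\]
The bracket is $O(y)$. By \eqref{der}, $|\tilde p|+|u_3|\le C(\|f\|_2+\|g_1\|_2)$ for all $y$. The norms $\|\eta\|_{L^1}$, $\|\eta\|_{L^2}$, $\|\eta'\|_{L^2}$ and $\|y\eta\|_{L^2}$ have orders $\delta^{1/2}$, $\delta^{1/4}$, $\delta^{-1/4}$ and $\delta^{3/4}$. Consequently $q_3(0)-\sqrt\delta\,m(\kappa\tilde\theta)(0)$ is bounded by the right side of \eqref{solv}.

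The tangential part of \eqref{m1} and the formula \eqref{con} for $\Pi_{3j}$ have the same form, with $(\tilde u_j,\mu,\rho\omega)$ in place of $(\tilde\theta,\kappa,\frac52\rho\omega)$. So $\Pi_{3j}(0)$ is bounded by the right side of \eqref{solv} as well. Inserting these bounds in \eqref{pair} proves the lemma, with $c_1=m(\kappa\psi_0)(0)$.
\end{proof}

\section{Instability of the expansion: Proof of Theorems \ref{T1} and \ref{T3}}\label{S4}

We use the variables $s=(t-t_0)/\delta$ and $X=(\bar X,y)=(x-x_0)/\delta$. Let $M$ be the Maxwellian of the shear flow at $(t_0,\bar x_0)$. Put
\[
\ell=|\log\eps|^2,\qquad S=A|\log\eps|,\qquad Q=\{0\le s\le S,\ |X|\le3\ell\}.
\]
Both theorems follow from a local statement.

\begin{proposition}\label{PL}
Let $0<\vs\le\frac14$, $\frac12<\alpha'<1$ and $C_1>0$. Theorem \ref{T1} holds with \eqref{E} replaced by
\begin{equation}\label{H}
|F-M|\le C_1\delta^{1/2+\vs}M^{\alpha'}\qquad\text{on }Q\times\R^3 .
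\end{equation}
The functions $\varphi,\vartheta$ and the number $A$ do not depend on $C_1$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T1}]
On $Q$ the parameters of $\M_\eps$ and $M$ differ by $O(\delta\ell)$. Hence \eqref{E} implies \eqref{H}, with $\vs=\min(\frac14,2\beta-\frac12)$ and any $\alpha'\in(\frac12,\min(\alpha,1))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
\emph{Uniqueness.} Let $D$ be the difference of two solutions with the same data up to some time. Diffuse reflection does not increase the flux of $|D|$. The Gaussian bounds therefore give, for every $R\ge1$ and some $c_2>0$,
\[
\frac{\mathrm d}{\mathrm dt}\iint e^{-|x|}|D|\le C_\eps\iint e^{-|x|}\nu|D|\le C_\eps R\iint e^{-|x|}|D|+C_\eps e^{-c_2R^2}.
\]
Applying Gr\"onwall's lemma and letting $R\to\infty$ shows that $D=0$ up to that time.

\emph{Closed sets.} For large $n$, let $\W_n$ consist of the $w\in\W$ with the following two properties.
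\begin{itemize}
\item There is a profile on $[0,1/n]$ with norm \eqref{prof} at most $n$ and with $T\ge1/n$.
\item For each $\eps\le\eps_n$, some solution with initial value $F_\eps^{in}$ satisfies \eqref{E} for this profile on $[0,1/n]$, with $C_0=n$, $\beta=\frac14+\frac1n$ and $\alpha=\frac12+\frac1n$.
\end{itemize}
Here $\eps_n\downarrow0$ is so small that the temperature of $\M_\eps$ is at least $1/(2n)$. Every regular $w$ belongs to some $\W_n$.

Let $w_j\in\W_n$ converge to $w$ in $\W$. A subsequence of the profiles converges in $C^2_{loc}$ to a profile with the same bounds. For fixed $\eps$ the solutions are bounded by a common Gaussian. So a subsequence converges weak-$*$, together with its traces. Velocity averages converge strongly on compact sets \cite{GLPS}, which allows us to pass to the limit in $B$. The limit is a solution and satisfies \eqref{E}. Thus $\W_n$ is closed.

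\emph{Empty interior.} Suppose that $\W_n$ contains a nonempty subset $\mathcal O$ of $\W$ that is open for some $C^m$ norm. Functions vanishing near $t=0$ are dense in $\W$, so $\mathcal O$ contains one. Adding a small bump to it, we obtain $w\in\mathcal O$ and $t_0\in(0,1/n)$ such that
\[
nt_0<(\tfrac53\inf T_E)^{1/2},\qquad w(t_0,\cdot)=0,\qquad \p_tw_{u,1}(t_0,0)\ne0 .
\]
The profile of $w$ vanishes at $t=0$, by \eqref{E} and the assumption on $F^{in}_\eps$. Hence $|u^b(t_0)|\le nt_0$. Subtracting the trace of the Euler momentum equation from \eqref{wall} gives, at $(t_0,0)$ and $\zeta=0$,
\[
\p_\zeta(\mu\p_\zeta u_1^b)=\rho_E^0\,\p_tw_{u,1}\neq0 .
\]
So $u^b_1(t_0,0,\cdot)$ is not identically zero, while it vanishes at $\zeta=0$ and at infinity. By Theorem \ref{T2}, the profile is unstable at $(t_0,0)$.

Take $N=m+1$, and let $w^\eps$ be $w$ with the temperature perturbation (b) from Proposition \ref{PL}. For small $\eps$ we have $w^\eps\in\mathcal O\subset\W_n$. By uniqueness, the solutions for $w$ and $w^\eps$ agree for $t\le t_0$, at every Knudsen number up to $\eps_n$. Hence the two profiles agree at $t_0$.

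Both profiles have norm at most $n$. So at Knudsen number $\eps$ both solutions satisfy \eqref{H}, with the same $M$ and with constants independent of $\eps$. This contradicts Proposition \ref{PL}. Each $\W_n$ is therefore nowhere dense.
\end{proof}

It remains to prove Proposition \ref{PL}. Put $b=\eps^N$ and
\[
A=\frac{2(N+2)}{\gamma_0},\qquad \eta_0=\min\Big(\frac{\gamma_0}2,\frac{\vs}{16A}\Big),\qquad \gamma=\gamma_0+\eta_0 .
\]
Fix a growing mode $(z,k)$ with $\Re z>\gamma_0-\eta_0$, and let $\Psi$ be given by Lemma \ref{LS}. A hat denotes the transform $\int_0^\infty\!\int_{\R^2}e^{-zs-ik\cdot\bar X}(\cdot)\d\bar X\d s$. Choose real test functions $\vartheta$ and $\varphi$ such that
\begin{equation}\label{seed}
\hat\vartheta\ne0,\qquad \int_{\R^3_+}e^{-ik\cdot\bar X}\l\varphi\sqrt M,\Psi\r\d X\ne0 .
\end{equation}
In case (a) we set $\vartheta=0$ in what follows. We assume that $F$ and $G$ both satisfy \eqref{H}, and derive a contradiction for small $\eps$. The symbol $O(\delta^\infty)$ denotes a quantity smaller than every power of $\delta$.

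\subsection{The equation for the difference}
Let $f=(G-F)/\sqrt M$ and $r=(\frac12(F+G)-M)/\sqrt M$. On $Q$ both are bounded by $C\delta^{1/2+\vs}e^{-c_2|v|^2}$ for some $c_2>0$. They satisfy
\begin{equation}\label{feq}
\mathcal Tf:=(\p_s+v\cdot\nabla_X+\P a\P+\delta^{-1}\L)f=g_1+\delta^{-1/2}g_2,
\end{equation}
where $g_1=-\P(af^\perp)$ and $g_2=\delta^{-1/2}\Gamma(r,f)-\sqrt\delta\,(af)^\perp$. Splitting the velocities at $|v|=\ell$ gives $|af|_2\le C\ell^3|f|_2+O(\delta^\infty)$. With \eqref{std} we obtain
\begin{equation}\label{gb}
|g_1|_2\le C|f^\perp|_2,\qquad |g_2|_{1/\nu}\le C\delta^\vs|f|_\nu+O(\delta^\infty).
\end{equation}

Let $M_w^F$ and $M_w^G$ be the wall Maxwellians of the two solutions. Let $j_F$ and $j_G$ be their outgoing mass fluxes. For $y=0$ and $v_3>0$,
\[
G-F=M_w^G\,(j_G-j_F)+(M_w^G-M_w^F)\,j_F .
\]
On $Q$, the wall parameters differ from $(U,T)(0)$ by $O(\delta\ell)$. Also $j_F$ differs from the outgoing flux of $M$ by $O(\sqrt\delta)$. Expanding $M_w^G-M_w^F$ in the temperature, we find
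\begin{equation}\label{fbc}
f=\D f+b\vartheta h_0+h,\qquad h_0=\frac1T\Big(\frac{|c|^2}{2T}-2\Big)\sqrt M,
\end{equation}
with
\begin{equation}\label{hb}
|h|_-\le C\delta\ell\,|f|_++Cb\sqrt\delta\,\mathbf 1_{\operatorname{supp}\vartheta}.
\end{equation}
Both $h_0$ and $h$ carry zero mass flux, because every wall Maxwellian has unit flux.

\subsection{Localization}
For a closed set $K\subset\{|X|\le2\ell\}$, let $\phi_K=(e^{-\operatorname{dist}(X,K)}-e^{-\ell/2})_+$. Then $|\nabla\phi_K|\le\phi_K+O(\delta^\infty)$. Suppose that $\vartheta$ vanishes on the support of $\phi_K$.

Multiply \eqref{feq} by $\phi_K(1+\delta\mathbf 1_{v_3<0})f$ and integrate. The left side controls $\delta^{-1}|f^\perp|_\nu^2$ in the interior and $|f-\D f|_+^2+\delta|f|_+^2$ on the wall. The last term absorbs $|h|_-^2\le C\delta^2\ell^2|f|_+^2$. By \eqref{std} and \eqref{gb}, the other terms are bounded by $C\int\phi_K|f|_2^2+O(\delta^\infty)$ plus a small fraction of the dissipation. Since $e^{CS}$ is a power of $\delta^{-1}$, Gr\"onwall's lemma gives, for $s_1\le S$,
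\begin{multline}\label{loc}
\int_0^{s_1}\Big(\int_K\big(|f|_2^2+\delta^{-1}|f^\perp|_\nu^2\big)\d X+\int_{K\cap\{y=0\}}\big(|f-\D f|_+^2+\delta|f|_+^2\big)\d\bar X\Big)\d s\\
\le Ce^{Cs_1}\int\phi_K|f(0)|_2^2\d X+O(\delta^\infty).
\end{multline}
Taking $K=\{\ell\le|X|\le2\ell\}$, we see in both cases (a) and (b) that $f$ is $O(\delta^\infty)$ in $L^2$ on this shell.

Let $\chi(s,X)$ be the product of a time cutoff and a space cutoff, with bounded derivatives. It equals $1$ for $s\le S-1$, $|X|\le\ell$, and vanishes for $s\ge S$ or $|X|\ge2\ell$. Put $\mathsf f=\chi f$. Then $\mathsf f$ satisfies \eqref{feq} and \eqref{fbc} with the data
\[
\mathsf g_1=\chi g_1+f\,(\p_s+v\cdot\nabla_X)\chi,\qquad \mathsf g_2=\chi g_2,\qquad \mathsf h=\chi h .
\]
A subscript $\gamma$ on a norm of Section \ref{S3} indicates a further $L^2$ norm for the measure $e^{-2\gamma s}\d s\d\bar X$ on $s>0$.

The error from the space cutoff is $O(\delta^\infty)$. The error from the time cutoff is small because $f$ is bounded and $e^{-\gamma S}\le b\eps^2$. \emph{This is where we use that $F$ and $G$ remain close to $M$ until time $S$.} We obtain
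\begin{equation}\label{src}
\begin{gathered}
\|\mathsf g_1\|_{2,\gamma}\le C\|\mathsf f^\perp\|_{2,\gamma}+Cb\delta^2,\qquad \|\mathsf g_2\|_{1/\nu,\gamma}\le C\delta^\vs\|\mathsf f\|_{\nu,\gamma}+Cb\delta^2,\\
|\mathsf h|_{-,\gamma}\le C\delta\ell\,|\mathsf f|_{+,\gamma}+Cb\sqrt\delta .
\end{gathered}
\end{equation}
For functions supported in $0\le s\le S$, $|\bar X|\le2\ell$, the Cauchy--Schwarz inequality gives, for each of our norms,
\begin{equation}\label{CS}
\|\hat g\|\le C\ell\sqrt S\,e^{2\eta_0S}\|g\|_\gamma\le\delta^{-\vs/2}\|g\|_\gamma .
\end{equation}

\subsection{Perturbation of the wall: Proof of Proposition \ref{PL}(b)}
We lift the boundary datum by a temperature layer at constant pressure,
\[
f_b=b\,\vartheta(s,\bar X)\,e^{-y/\sqrt\delta}\,\frac1T\Big(\frac{|c|^2}{2T}-\frac52\Big)\sqrt M .
\]
Then $f_b=\P f_b$, $\|f_b\|_{\nu,\gamma}\le Cb\delta^{1/4}$, and $f_b-\D f_b=b\vartheta h_0$ on the wall. The only singular term in $\mathcal Tf_b$ is
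\[
-\delta^{-1/2}b\,\vartheta\, e^{-y/\sqrt\delta}\,T^{-2}\B_3,
\]
and it is orthogonal to $\ker\L$. So $\mathcal Tf_b$ is a source of the form in \eqref{R}, of size $O(b\delta^{1/4})$.

The function $f_r=\mathsf f-f_b$ vanishes at $s=0$ and has boundary datum $\mathsf h$. Extend it by zero to $s<0$, and take the Fourier transform of $e^{-\gamma s}f_r$ in $(s,\bar X)$. Theorem \ref{TR}, Plancherel's theorem and \eqref{src} give
\[
\E(f_r)_\gamma\le C\delta^\vs\,\E(f_r)_\gamma+Cb\delta^{1/4}.
\]
The left side is finite, so $\E(f_r)_\gamma\le Cb\delta^{1/4}$.

The transform $\hat{\mathsf f}$ solves \eqref{R} at the growing mode. By \eqref{src} and \eqref{CS},
\[
\|\hat{\mathsf f}\|_2+\delta^{-1/2}\big(\|\hat{\mathsf f}^\perp\|_2+\|\hat{\mathsf g}_1\|_2\big)\le Cb\delta^{1/4-\vs/2},\qquad \|\hat{\mathsf g}_2\|_{1/\nu}\le Cb\delta^{1/4+\vs/2}.
\]
The flux moments of $\hat f_b$ at the wall are $\tilde\theta=b\hat\vartheta$ and $\tilde u=0$. Applying \eqref{tr} to $\hat f_r$, we see that those of $\hat{\mathsf f}$ satisfy
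\[
|\tilde\theta(0)-b\hat\vartheta|+|\tilde u(0)|\le Cb\delta^{1/4-\vs/2}.
\]
Now apply \eqref{solv} and divide by $b\sqrt\delta$. This gives
\[
|c_1\hat\vartheta|\le C\big(\delta^{1/4-\vs/2}+\delta^{\vs/2}\big),
\]
which contradicts \eqref{seed} for small $\delta$. \qed

\subsection{Perturbation of the initial state: Proof of Proposition \ref{PL}(a)}
Here $f(0)=b\varphi\sqrt M+O(b\sqrt\delta)$, and its support is a fixed compact set. By \eqref{loc} with $K=\{|X|\le2\ell\}$ and $s_1=1$, the part of $\E(\mathsf f)_\gamma$ coming from $0\le s\le1$ is at most $Cb$.

Multiply $\mathsf f$ by a time cutoff that vanishes near $s=0$ and equals $1$ for $s\ge1$. This creates a source of type $g_1$ and size $O(b)$. Theorem \ref{TR} and \eqref{src} give, as above, $\E(\mathsf f)_\gamma\le Cb$.

The transform $\hat{\mathsf f}$ solves \eqref{R} at the growing mode, with
\[
g_1=\int_{\R^2}e^{-ik\cdot\bar X}f(0)\d\bar X+\hat{\mathsf g}_1,\qquad g_2=\hat{\mathsf g}_2,\qquad h=\hat{\mathsf h}.
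\]
By \eqref{src}, \eqref{CS} and \eqref{tr},
\[
|\tilde\theta(0)|+|\tilde u(0)|+\|\hat{\mathsf f}\|_2+\delta^{-1/2}\big(\|\hat{\mathsf f}^\perp\|_2+\|\hat{\mathsf g}_1\|_2\big)\le Cb\delta^{-\vs/2},\qquad \|\hat{\mathsf g}_2\|_{1/\nu}\le Cb .
\]
Thus \eqref{solv} bounds the integral in \eqref{seed} by $C\delta^{1/4}$. This is a contradiction for small $\delta$. \qed

\appendix
\section{Vanishing of growing modes for the Couette problem}

Let $A_0(Z)=\int_{e^{i\pi/6}Z}^\infty\mathrm{Ai}(t)\d t$. We use the following result of Romanov \cite{Ro}; see also \cite[Section 8]{CLWZ}. \emph{In the half-plane $\Im Z\le0$, the function $A_0$ has no zeros and $\Re(A_0'/A_0)<0$.}

\begin{lemma}\label{LA}
Let $\Re\lambda>0$, $b_2\in\R$ and $K>0$. Let $\Omega\in L^2((1+Y^2)^{-1}\d Y)$ solve $\Omega''=(\lambda+ib_2Y)\Omega$, either on $\R$, or on $\R_+$ with $\int_0^\infty e^{-KY}\Omega\d Y=0$. Then $\Omega=0$.
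\end{lemma}

\begin{proof}
We have $(|\Omega|^2)''\ge2\Re\lambda\,|\Omega|^2$. So $|\Omega|^2$ grows exponentially in any direction in which it is positive and nondecreasing at some point. On $\R$ this forces $\Omega=0$. On $\R_+$ it shows that $\Omega(0)=0$ implies $\Omega=0$, so the admissible solutions of the differential equation form a space of dimension at most one.

If $b_2=0$, this space is spanned by $e^{-\sqrt\lambda Y}$, whose integral against $e^{-KY}$ is not zero. Otherwise, by conjugation and scaling, we may assume $b_2=1$. The space is then spanned by $A_0'(Z+Y)$ with $Z=-i\lambda$, and
\[
\int_0^\infty e^{-KY}A_0'(Z+Y)\d Y=-A_0(Z)+K\int_0^\infty e^{-KY}A_0(Z+Y)\d Y .
\]
By Romanov's result, $|A_0(Z+Y)|<|A_0(Z)|$ for $Y>0$. So the right side is not zero.
\end{proof}

\end{document}
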